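# Four-colorings of the square lattice: exponential mixing and rapid Glauber dynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the four-state Potts antiferromagnet on $\mathbb Z^2$ has a unique Gibbs measure and exponentially decaying correlations at every temperature. This includes zero temperature, where the model is the uniform proper four-coloring. We also prove that Glauber dynamics for four-colorings mixes in polynomial time on rectangles with free boundary. With $n$ sites and shorter side $s$, its relaxation time is $\Theta(ns^2)$. The factor $s^2$ comes from a conserved topological charge. Combined with an estimate of Platnick and Randall, our method also gives spatial mixing for five colors. It follows that proper $q$-colorings of $\mathbb Z^2$ have a unique Gibbs measure exactly when $q\ge4$.

## 1. Introduction

For $\beta\in[0,\infty]$ put $\theta=1-e^{-\beta}$. The $q$-state Potts antiferromagnet $\mu_H$ on a finite graph $H$ gives a coloring $\sigma$ probability proportional to
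$$\prod_{uv\in E(H)}\bigl(1-\theta\,\mathbf 1[\sigma_u=\sigma_v]\bigr).$$
At $\beta=\infty$ this is the uniform measure on proper colorings.

A *box* is a rectangle $\Lambda\subset\mathbb Z^2$ with at least two vertices on each side. A *boundary condition* $\xi$ gives each outside neighbor of $\Lambda$ a color or leaves it free. It need not be proper. The resulting measure on colorings of $\Lambda$ is $\mu_\Lambda^\xi$.

### Previous results

For $q\le3$ there are frozen colorings of $\mathbb Z^2$, so the zero-temperature Gibbs measure is not unique [2]. Uniqueness was proved for $q\ge7$ by Salas and Sokal [18] and for $q=6$ by Achlioptas, Molloy, Moore and Van Bussel [1]. Goldberg, Jalsenius, Martin and Paterson [9] proved strong spatial mixing for $q\ge6$ at all temperatures, and for $q=4,5$ at high enough temperature. Simulations have long indicated that $q=4$ is disordered down to zero temperature [8]. Alon, Briceño, Chandgotia, Magazinov and Spinka [2] ask for which $q$ uniqueness holds.

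*Glauber dynamics* picks a uniform vertex and a uniform color, and recolors the vertex if the result is proper. On rectangles with free boundary it mixes rapidly for $q=3$ [10] and for $q\ge6$ [1, 9]. Platnick and Randall [17] recently proved rapid mixing for $q=5$. For $q=4$ they gave a randomized counting algorithm for bipartite planar graphs, with running time $\tilde O(n^{13})$, and a polynomial-time sampler. They left open rapid mixing for four colors and spatial mixing for five.

### New results

Distances are in the maximum norm, and $B_r(v)$ is the ball of radius $r$ about $v$. The letters $c,C$ denote positive absolute constants.

**Theorem A.** *Let $q=4$ and $\beta\in[0,\infty]$. If two boundary conditions on a box $\Lambda$ differ only at $v$, then the marginals of the two measures on $\Lambda\setminus B_r(v)$ are within total variation distance $Ce^{-cr}$.*

*Consequently there is a unique Gibbs measure on $\mathbb Z^2$, and its correlations decay exponentially. In particular, proper four-colorings of $\mathbb Z^2$ have a unique measure of maximal entropy.*

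Some restriction on the shape is necessary. The neighbors of a single row can leave only two colors available along the whole row [2].

**Theorem B.** *On a box with free boundary, $n$ sites and shorter side $s$, the inverse spectral gap of Glauber dynamics for proper four-colorings satisfies*
$$c\,ns^2\le t_{\rm rel}\le C\,ns^2 .$$
*Hence $t_{\rm mix}(\varepsilon)\le Cns^2\,(n+\log(1/\varepsilon))$.*

Theorems A and B use no computer assistance. The next result takes the computer-assisted estimate of [17] as an input.

**Theorem C.** *The conclusions of Theorem A also hold for proper five-colorings. Thus proper $q$-colorings of $\mathbb Z^2$, $q\ge2$, have a unique Gibbs measure if and only if $q\ge4$.*

**Corollary D.** *For $q=4,5$, proper colorings of an $n$-site box with any boundary condition can be sampled within total variation distance $\varepsilon$ in $O(n\log(n/\varepsilon))$ operations. The number of four-colorings of any finite subgraph of $\mathbb Z^2$ has a deterministic fully polynomial approximation scheme.*

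### Outline

We represent four-colorings by a random subgraph $\omega$ weighted by the size of the kernel of its Laplacian modulo two. This measure lies strictly below the *critical* random-cluster measure of the four-state *ferromagnet* (Section 2). We deduce that a boundary condition affects only a number of sites proportional to the perimeter (Section 3). In two dimensions this implies spatial mixing (Section 4), a step in the spirit of Martinelli, Olivieri and Schonmann [13].

Spatial mixing does not suffice for Theorem B. Single-site moves can be blocked, and they conserve a charge (Section 5). We show that in a typical environment the charge is the only obstruction to a local change (Section 6), and then carry the charge to the free boundary (Section 7). This last step follows the strategy of Martinelli, Shapira and Toninelli for the Kob–Andersen lattice gas [14].

### Preliminaries

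Write $\partial A$ for the set of outside neighbors of $A$. Write $W(\mu,\nu)$ for the least expected number of disagreeing vertices in a coupling of $\mu$ and $\nu$. The following is a special case of degree-choosability [7].

**Lemma 1.1.** *Let $q\ge4$, and let every component of the finite set $A\subset\mathbb Z^2$ contain a $2\times2$ square. For any colors on $\partial A$, one can color $A$ so that no edge meeting $A$ is monochromatic.*

*Proof.* In each component, color greedily in order of decreasing graph distance from the square. Each vertex outside the square still has an uncolored neighbor when it is treated. The square is left with lists of size at least two, and a four-cycle can be colored from such lists. ∎

So the partition function of such a set $A$ always lies in $[1,q^{|A|}]$. This has the following consequence.

**(F)** Let $U\subset\Lambda$ be a union of $2\times2$ squares containing the neighbor in $\Lambda$ of every vertex where $\xi\ne\xi'$. On $\Lambda\setminus U$, the density of $\mu_\Lambda^{\xi'}$ with respect to $\mu_\Lambda^\xi$ is $g/\mu_\Lambda^\xi(g)$, where $g$ depends only on the colors of $\partial U$ and $q^{-|U|}\le g\le q^{|U|}$.

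## 2. A subcritical graphical representation

In Sections 2 and 3, $q=4$ and $H=(V,E)$ is any finite subgraph of $\mathbb Z^2$. Constants do not depend on $H$ or $\beta$.

### 2.1 The representation

Encode a coloring by $x,y\in\mathbb F_2^V$. An even vertex has color $(x_v,y_v)$, and an odd vertex has color $(x_v+1,y_v+1)$. This is a staggered form of the hues and shades of [17]. For $e=uv$ put $\nabla_ex=x_u+x_v$. Then $e$ is monochromatic exactly when $\nabla_ex=\nabla_ey=1$.

For $\omega\subset E$, let $L_\omega$ be the Laplacian of $(V,\omega)$ over $\mathbb F_2$, so that
$$y\cdot L_\omega x=\sum_{e\in\omega}\nabla_ex\,\nabla_ey .$$
Define a law $\mathbb P_H$ in three steps.

1. Put each edge in a set $a$ independently with probability $\theta$. Take a uniform subset $\omega\subset a$ and an independent uniform $x$.
2. Condition on $L_\omega x=0$.
3. Let $\kappa=\{e\in a:\nabla_ex=1\}$. Choose $y$ uniformly among the functions that are constant on each cluster of $\kappa$.

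**Lemma 2.1.**

1. *The coloring encoded by $(x,y)$ has law $\mu_H$.*
2. *The law of $\omega$ is $\phi_H(\omega)\propto\bigl(\tfrac{\theta}{2-\theta}\bigr)^{|\omega|}\,|\ker L_\omega|$. Given $\omega$, the restrictions of $x$ to the $\omega$-clusters and the edge states of $a$ are all independent.*
3. *Fix $S\subset V$. Condition on $x|_S$ and on the states in $a,\omega$ of the edges meeting $S$, with no edge of $\omega$ leaving $S$. Then $(a,\omega,x)$ on $H-S$ has its law under $\mathbb P_{H-S}$.*
4. *$\mathbb P_H(u\leftrightarrow v\text{ in }\kappa)\le\mathbb P_H(u\leftrightarrow v\text{ in }\omega)$.*

*Proof.* The equation $L_\omega x=0$ says that $\omega\cap\kappa$ has even degrees. Given $a$ and $x$, this has probability $2^{k(\kappa)-|V|}$, where $k$ counts clusters. There are $2^{k(\kappa)}$ choices of $y$. So $(a,x,y)$ has its product law conditioned on $a$ containing no monochromatic edge. Summing over $a$ gives (1).

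Parts (2) and (3) hold because the equation $L_\omega x=0$ splits over the clusters of $\omega$.

For (4), the left side equals $\mathbb E(-1)^{y_u+y_v}$. Since $\mu_H$ is symmetric in $x$ and $y$, this equals $\mathbb E(-1)^{x_u+x_v}$. Given $\omega$, the latter expectation vanishes if $u$ and $v$ are in different clusters, because the indicator of a cluster lies in $\ker L_\omega$. ∎

### 2.2 Comparison with the random-cluster model

In this paper a *random-cluster measure* has a finite set of random edges, with all other edges of $\mathbb Z^2$ fixed open or closed. Its weights are $4^{k(\omega)}\prod_e e^{J_e\omega_e}$ with $J_e\in[0,\log2]$, where $k$ counts the clusters that meet random edges.

We use the FKG inequality, monotonicity in the fixed edges, and the formula $\partial_{J_e}\mathbb Eg=\operatorname{Cov}(g,\omega_e)$; see [11]. In particular, if $g,g'$ are increasing and $\mathcal F$ is generated by a set of edges, then both terms on the right of
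$$\operatorname{Cov}(g,g')=\mathbb E\operatorname{Cov}(g,g'\mid\mathcal F)+\operatorname{Cov}\bigl(\mathbb E[g\mid\mathcal F],\mathbb E[g'\mid\mathcal F]\bigr)\tag{2.1}$$
are nonnegative. We also use one deep result.

**Subcritical decay** [3, 6]. *The critical value is $J=\log2$. For constant $J<\log2$, under the wired measure on $B_r(v)$, the vertex $v$ is joined to the boundary with probability at most $e^{-c(J)r}$.*

A *domino* is a translate of $\{0,1,2\}\times\{0,1\}$ by a vector of $4\mathbb Z^2$. It has seven edges, and its *middle edge* is shared by its two unit squares.

**Lemma 2.2.** *The ratio $\rho(\omega)=\phi_H(\omega)/(2^{|\omega|}4^{k(\omega)})$, taken to be zero unless $\omega\subset E$, is decreasing. If five vertices of a domino are isolated, then opening its seven edges multiplies $\rho$ by at most $1/4$.*

*Proof.* Opening $uv$ adds $bb^{\mathsf T}$ to $L_\omega$, where $b=\mathbf 1_u+\mathbf 1_v$. So the kernel at most doubles. If $u$ and $v$ were already connected, the denominator doubles.

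Otherwise, sum the equation $(L_\omega+bb^{\mathsf T})x=0$ over the old cluster of $u$. This gives $x_u=x_v$. Hence the new kernel is $\ker L_\omega\cap\{x_u=x_v\}$, which has half the size of the old one. The denominator is also halved. Since $\theta/(2-\theta)\le1$, the first claim follows.

For the second claim, let $u$ be the sixth vertex, and use the variables $x_w-x_u$ at the other five. The new bilinear form is the direct sum of the old form on the remaining vertices and the reduced Laplacian of the domino. The latter is invertible over $\mathbb F_2$, since the domino has $15$ spanning trees. So the size of the kernel is multiplied by $2^{-5}$, while the denominator is multiplied by $2^74^{-5}=2^{-3}$. ∎

To exploit this strict inequality we compare the influences of nearby edges, an idea from [4].

**Lemma 2.3.** *In a random-cluster measure, let $e,f$ be perpendicular random edges at a vertex $u$. Suppose that the other two edges at $u$ are random or closed, and that the other two edges of the unit square containing $e,f$ are random or open. Then $\operatorname{Cov}(g,\omega_f)\ge c\operatorname{Cov}(g,\omega_e)$ for every increasing $g$.*

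*Proof.* Let $F$ consist of $f$ and the random edges among those four. Put $h=\mathbb E[\omega_f\mid\omega\text{ off }F]$, an increasing function.

Condition on the edges off $F\cup\{e\}$. With probability at least $c$, the other two edges at $u$ are closed and the other two edges of the square are open. The four states of $(e,f)$ then have weights $4,e^{J_e},e^{J_f},e^{J_e+J_f}$, so their covariance is at least $c$. By (2.1), the covariance of $\omega_e$ and $\omega_f$ given the edges off $F\cup\{e\}$ is also bounded below. Thus opening $e$ always raises $h$ by at least some $c>0$, and $h-c\,\omega_e$ is increasing. By (2.1) and FKG,
$$\operatorname{Cov}(g,\omega_f)\ge\operatorname{Cov}(g,h)\ge c\operatorname{Cov}(g,\omega_e).\qquad∎$$

**Proposition 2.4.**

(a) *Under $\phi_H$, given the states of all edges not meeting $B_{r-1}(v)$, the cluster of $v$ reaches distance $r$ with probability at most $Ce^{-cr}$.*

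(b) *Let $H,H'$ differ only in edges at $v$. Their triples $(a,\omega,x)$ can be coupled to agree on $H-S$, where the random set $S\ni v$ reaches distance $r$ from $v$ with probability at most $Ce^{-cr}$.*

*Proof.* We explore $\omega\sim\phi_H$ and $\omega'\sim\phi_{H'}$ together. For (a), take $\omega'=\omega$ and keep the conditioning throughout.

Start with $S=\{v\}$. While some unrevealed edge has exactly one endpoint in $S$, reveal it in both configurations using a common uniform variable. If it is open in either, add its other endpoint to $S$. We impose one rule on the order: when a domino is first touched by $S$, the next edge revealed is an edge of that domino.

At the end, all edges leaving $S$ are closed in both configurations. By Lemma 2.1(3), we can take the two triples equal on $H-S$. It remains to bound the probability that $S$ reaches distance $r\ge10$. We stop when it does.

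Let $D$ be the set of edges meeting $B_{r-1}(v)$, and consider only the dominoes inside that ball. At each step, let $\psi$ be the random-cluster measure on the unrevealed edges of $D$, with edges outside $D$ open and revealed edges as in $\omega\cup\omega'$. Set $J_e=\log2$, with two exceptions:

- on the middle edge of each untouched domino, $J_e=\log2-\epsilon_1$;
- if a domino has just been touched, $J_e=\log2-\epsilon_0$ on the edge about to be revealed.

The constants $0<\epsilon_1\le\epsilon_0$ are chosen below.

*Step 1: $\psi$ dominates the conditional laws of $\omega$ and $\omega'$.* For each untouched or just-touched domino, form a block from the unrevealed edges at its vertices outside $S$. The block contains all seven edges of the domino, and all other edges at those vertices are closed. These blocks are disjoint. Make each remaining unrevealed edge of $D$ a block by itself.

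By coupling the block heat-bath chains and using monotonicity of $\psi$, it suffices to prove domination on one block with the same configuration outside it. For a single edge this follows from Lemma 2.2.

On a domino block, let $\psi_0$ be the measure with $J\equiv\log2$, and let $e$ be the exceptional edge. The conditional law $\phi$ of $\omega$ is proportional to $\rho\psi_0$. Normalize $\rho$ to equal $1$ when the block is closed. By Lemma 2.2, opening some domino edge $f$ in some configuration lowers $\rho$ by at least $3/28$. By (2.1), $\operatorname{Cov}_{\psi_0}(-\rho,\omega_f)\ge c$.

Lemma 2.3, applied at the five or six vertices outside $S$, compares any two edges of the domino. Hence $\operatorname{Cov}_{\psi_0}(-\rho,\omega_e)\ge c$. As $\rho\le1$, this gives $\phi(\omega_e=1)\le\psi_0(\omega_e=1)-c$. For small $\epsilon_0$, the edge $e$ is therefore at least as likely to be open under $\psi$ as under $\phi$. Given $\omega_e$, the measures $\psi$ and $\psi_0$ coincide, increase with $\omega_e$, and dominate $\phi$ by FKG. This proves Step 1.

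*Step 2: a supermartingale.* Let $A$ be the event that $v$ is joined to distance $r$. By Step 1, the next edge is open in $\omega\cup\omega'$ with probability at most its $\psi$-probability. So revealing it does not increase $\psi(A)$ in expectation.

When a domino is touched, we also raise $J$ by $\epsilon_1$ on its middle edge and lower $J$ by $\epsilon_0$ on the next edge. By Lemma 2.3 and the derivative formula, $\psi(A)$ does not increase along this interpolation if $\epsilon_1/\epsilon_0$ is small.

Thus $\psi(A)$ is a supermartingale, and it equals $1$ if $S$ reaches distance $r$. The probability of that event is at most $\psi_*(A)$, where $\psi_*$ is the wired measure on $D$ with all middle edges lowered by $\epsilon_1$.

*Step 3: the initial value.* In a wired measure on $D$, Lemma 2.3 applies at every vertex of $B_{r-1}(v)$. Every edge is within bounded distance of a middle edge, so
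$$\sum_{e\in D}\operatorname{Cov}(\mathbf 1_A,\omega_e)\le C\sum_{e\text{ middle}}\operatorname{Cov}(\mathbf 1_A,\omega_e).$$
Interpolating linearly, we see that $\psi_*(A)$ is at most the wired probability of $A$ with $J\equiv\log2-\epsilon_1/C$. Subcritical decay completes the proof. ∎

By Lemma 2.1(4) and a union bound, a $\kappa$-cluster also reaches distance $r$ with probability at most $Ce^{-cr}$. In particular its expected size is bounded.

## 3. The cost of a boundary condition

**Lemma 3.1.** *If $H,H'$ differ only in edges at $v$, then $\mu_H$ and $\mu_{H'}$ can be coupled so that each vertex $w$ disagrees with probability at most $Ce^{-c|w-v|}$. In particular $W(\mu_H,\mu_{H'})\le C$.*

*Proof.* Use Proposition 2.4(b). A $\kappa$-cluster that avoids $S\cup\partial S$ is a cluster in both copies, and we give it the same value of $y$ in both. Then $w$ disagrees only if $S$, or the $\kappa$-cluster of $w$, reaches distance $|w-v|/2-1$. ∎

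For a fixed $S\subset V$, take the $\kappa$-clusters meeting $S$ together with their neighbors. Let $\hat S$ be the union of the $\omega$-clusters meeting this set.

**Lemma 3.2.** $\mathbb E_H\,e^{c|\hat S|}\le e^{C|S|}$.

*Proof.* Tile the plane by squares of side $K$. For such a square $Q$, let $Q^j$ be its $jK$-neighborhood. Define two events:

- $F_Q$: some vertex of $Q^1$ is joined to distance $K$ in $\omega$;
- $E_Q$: some vertex of $Q$ is joined to distance $K$ in $\kappa$.

Call $Q$ *bad* if either occurs, and put $g_Q=\mathbb P_H(Q\text{ bad}\mid\omega)$. When $F_Q$ fails, all $\omega$-clusters meeting $Q^1$ lie strictly inside $Q^2$. By Lemma 2.1(2), $g_Q$ depends only on $H$ and $\omega$ inside $Q^2$. Also, squares with disjoint sets $Q^4$ are bad independently given $\omega$.

Condition on the edges not contained in $Q^4$. Let $S'$ be the union of the $\omega$-clusters of all vertices outside the interior of $Q^4$. By Proposition 2.4(a), $S'$ meets $Q^3$ with probability at most $CK^2e^{-cK}$. If it does not, the remaining configuration has law $\phi_{H-S'}$, under which $g_Q$ has mean at most $CK^2e^{-cK}$. So the conditional mean of $g_Q$ is at most $\epsilon=CK^2e^{-cK}$. Among any $m$ squares, at least $m/81$ have disjoint sets $Q^4$. Hence all $m$ are bad with probability at most $\epsilon^{m/81}$.

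Let $\mathcal B$ be the set of bad squares that can be reached from a square meeting $S$ by jumps of at most five squares, each landing on a bad square. A cluster of either type with diameter at least $2K$ lies entirely in bad squares. It follows that $|\hat S|\le121K^2(|S|+|\mathcal B|)$.

There are at most $C^{|S|+m}$ possibilities for $\mathcal B$ of size $m$. For a large fixed $K$ we therefore get $\mathbb Ee^{|\mathcal B|}\le C^{|S|}$. ∎

**Proposition 3.3.** *For every box $\Lambda$ with longer side $\ell$, and all boundary conditions $\xi,\xi'$,*
$$W(\mu_\Lambda^\xi,\mu_\Lambda^{\xi'})\le C\ell.\tag{3.1}$$

*Proof.* We first show that every event $A$ of positive probability determined by the colors on $S$ satisfies
$$W\bigl(\mu_H(\cdot\mid A),\mu_H\bigr)\le C\bigl(|S|+\log(1/\mu_H(A))\bigr).\tag{3.2}$$
By Jensen's inequality and Lemma 3.2, $\mathbb E[|\hat S|\mid A]$ obeys a bound of this form.

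Condition on $\hat S$, on $x|_{\hat S}$, on the states in $a,\omega$ of the edges meeting $\hat S$, and on $y|_S$. These data determine $A$ and the $\kappa$-clusters of $S$. By Lemma 2.1(3), the triple on $H-\hat S$ has its law under $\mathbb P_{H-\hat S}$.

Resample $y$ on the $\kappa$-clusters of $H-\hat S$ that meet $\partial\hat S$, and give the vertices of $\hat S$ independent uniform colors. This changes at most $C|\hat S|$ vertices in expectation. The result has law $\mu_{H'}$, where $H'$ is $H$ with the edges meeting $\hat S$ deleted. By Lemma 3.1, $W(\mu_{H'},\mu_H)\le C|\hat S|$. Averaging proves (3.2).

Now let $S\subset\partial\Lambda$ be the set of vertices colored by $\xi$. Let $H$ be $\Lambda$ with $S$ attached by pendant edges, and let $A=\{\sigma|_S=\xi\}$. The marginal of $\mu_H$ on $\Lambda$ is the free measure $\mu_\Lambda$. Lemma 1.1, applied to the two outer layers of $\Lambda$, gives $\mu_H(A)\ge e^{-C\ell}$. So $W(\mu_\Lambda^\xi,\mu_\Lambda)\le C\ell$, and (3.1) follows. ∎

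## 4. Spatial mixing

Sections 4.1 and 4.2 use only $q\ge4$ and (3.1).

### 4.1 Changing one boundary vertex

**Lemma 4.1.** *There is a function $\eta(\ell)\to0$ such that $W(\mu_\Lambda^\xi,\mu_\Lambda^{\xi'})\le\eta(\ell)\,\ell$ whenever the box $\Lambda$ has sides at most $\ell$ and $\xi,\xi'$ differ at one vertex $v$.*

*Proof.* Put $\Lambda_r=\Lambda\cap B_r(v)$, with $r\ge10$. Take two boundary conditions on $\Lambda_{2r}$ that agree on $\partial\Lambda$, and couple the two measures by (3.1). Some fixed layer $\Lambda_{j+1}\setminus\Lambda_j$, with $r+3\le j<2r$, has at most $C$ expected disagreements. With probability at least $1/2$ it has at most $2C$.

Given such a pair of layer colorings, apply (F) to $\Lambda_j$ with one $2\times2$ square for each disagreement. This couples the colorings of $\Lambda_{r+1}$ to agree with probability at least $c$. So the two original marginals on $\Lambda_{r+1}$ are within total variation distance $1-c/2$.

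Iterate over dyadic scales using the Markov property. Any two boundary conditions on $\Lambda_r$ that agree on $\partial\Lambda$ then give marginals on $\Lambda_{10}$ within distance $\tau(r)$, where $\tau(r)\to0$ uniformly.

Next apply (F) to $\xi,\xi'$ with a single square $U$. The function $g$ depends only on $\Lambda_{10}$. So on $\Lambda\setminus\Lambda_r$ the density of $\mu_\Lambda^{\xi'}$ with respect to $\mu_\Lambda^\xi$ is $1+O(\tau(r))$. Couple the layer $\Lambda_{r+1}\setminus\Lambda_r$ to agree with probability at least $1-C\tau(r)$. When it agrees, make everything beyond it agree.

When it does not, split $\Lambda\setminus\Lambda_{r+1}$ into at most four rectangles. Couple their outer layers arbitrarily and their interiors by (3.1); interiors of width one are coupled arbitrarily. This costs at most $C\ell$. Altogether,
$$W(\mu_\Lambda^\xi,\mu_\Lambda^{\xi'})\le(2r+3)^2+C\tau(r)\ell .$$
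Take $r=\lceil\ell^{1/3}\rceil+10$. ∎

### 4.2 Proof of Theorem A

We use a tiled heat-bath chain, as in [5]. Fix a large $M$. Choose a residue class of rows and a residue class of columns modulo $M$, and call these lines *walls*. The choice is uniform subject to one condition: no wall is within distance $10$ of a parallel side of $\Lambda$. Each vertex then lies on a wall with probability at most $4/M$.

The components of $\mathbb Z^2$ minus the walls are *cells*. A cell that meets $\Lambda$ meets it in a box. One step of the chain chooses the walls and resamples all these boxes given the walls and $\xi$. The chain is defined on all colorings, proper or not, and is reversible for $\mu_\Lambda^\xi$.

Use the Hamming metric, either unweighted or with weight $e^{|u-v|/M}$ at $u$. Suppose two colorings differ only at $u$. If $u$ is off the walls, the disagreement disappears. Otherwise it affects at most two cells, which we couple by Lemma 4.1. By path coupling [12], one step contracts the transport distance by the factor
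$$\frac4M\bigl(1+2e\,\eta(M)M\bigr)\le\frac12$$
for all large $M$.

Changing $\xi$ at $v$ affects at most one cell, and so changes one step by at most $eM^2$ in the weighted metric. The two stationary measures are therefore within weighted transport distance $2eM^2$. In an optimal coupling, a disagreement outside $B_r(v)$ has probability at most $2eM^2e^{-r/M}$. This is the stated bound.

Changing boundary vertices one at a time gives uniqueness and exponential decay of correlations. Every measure of maximal entropy is a Gibbs measure, by the Lanford–Ruelle theorem. ∎

The contraction also gives the chain a spectral gap of at least $1/2$ [12]. So for every sufficiently large $M$,
$$\operatorname{Var}f\le2\,\mathbb E\operatorname{Var}(f\mid\text{colors on the walls}),\tag{4.1}$$
where the expectation includes the choice of walls.

### 4.3 Proof of Theorem C

It suffices to prove (3.1) for five-colorings. Let $\Lambda$ have $h$ rows and $w$ columns. Let $P$ be the chain that resamples a uniformly chosen pair of adjacent rows, with free boundary. Platnick and Randall [17, Lemma 3.1 and proof of Theorem 1.3] show that, for any two proper five-colorings, $P$ contracts expected Hamming distance by the factor $1-3\cdot10^{-5}/(h-1)$.

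Let $P^\xi$ be the same chain with boundary condition $\xi$. Stationarity and the triangle inequality give
$$W(\mu_\Lambda^\xi,\mu_\Lambda)\le C(h-1)\max_{\sigma\text{ proper}}W\bigl(P^\xi(\sigma,\cdot),P(\sigma,\cdot)\bigr).$$
The top and bottom strips each cost at most $2w$. On any other strip, the two boundary conditions differ only at the ends. Change one end at a time. By (F), the third column from that end can be coupled to agree with probability at least $5^{-8}$, and then all later columns agree. After a failure, repeat on the remaining columns. So these strips cost $O(1)$ each.

Averaging over strips gives $W(\mu_\Lambda^\xi,\mu_\Lambda)\le C(h+w)$. The classification of $q$ now follows from Theorem A and [2, 9]. ∎

### 4.4 Proof of Corollary D

For sampling, run the tiled chain for $\lceil\log_2(n/\varepsilon)\rceil$ steps. Each step takes $O(n)$ operations.

For counting, let $Z(H)$ be the number of proper four-colorings. For $e=uv$,
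$$Z(H)/Z(H-e)=\mu_{H-e}(\sigma_u\ne\sigma_v)\ge\mathbb P_{H-e}(y_u=y_v)\ge1/2 .$$
Isolate the vertices at distance $r$ from $u$ one at a time. By Lemma 3.1 this changes the ratio by at most $Cre^{-cr}$. The new ratio can be computed by transfer matrices in time $e^{O(r)}$. Take $r=C\log(|V|/\varepsilon)$ and multiply the ratios over successive edge deletions. ∎

## 5. The conserved charge

From now on all colorings are proper four-colorings. A *move* recolors one vertex and keeps the coloring proper.

### 5.1 Definition

Read the colors of a unit square $p$ counterclockwise from an even corner. Let $\chi(p)$ be the sign of the resulting permutation if the four colors are distinct, and $0$ otherwise. The two even corners give the same value. The *charge* of a change at finitely many vertices is the change in $\sum_p\chi(p)$. A related degree is used for triangulations in [16].

**Lemma 5.1.** *A change in the interior of a rectangle has charge divisible by $6$. A single move there has charge $0$.*

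*Proof.* Let $t_0,\dots,t_3$ be the vertices of a regular tetrahedron centered at the origin. Send an even site of color $i$ to $t_i$ and an odd site of color $i$ to $-t_i$. Edges go to edges of a cube. A four-colored square goes to a face, with orientation $\chi(p)$ under a fixed convention, and other squares are degenerate.

The difference between the images of two colorings with the same boundary is a $2$-cycle on the cube. So it covers all six faces the same signed number of times. For a single move, the neighbors of the moved vertex use at most two colors. At most one face is then involved, and the cycle is zero. ∎

### 5.2 Recoloring a path

Consider a path with sites $0,\dots,m+1$ and fixed end colors $a,b$. Define a two-dimensional complex $X$ whose vertices are the colorings and whose edges are the moves. Add a triangle for any three colorings that differ at one common site. Add a square for any two moves at different sites that can be made in either order.

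**Lemma 5.2.** *For $m\ge4$, the complex $X$ is connected and $\pi_1(X)$ is cyclic.*

*Proof.* Let $Y_m(A)$ be the corresponding complex on the sites $0,\dots,m$, with color $a$ at site $0$ and a color from $A$ at site $m$. Write $\bar A$ for the complementary set of colors. Then $X=Y_m(\overline{\{b\}})$. We consider sets $A$ of size two or three.

Each $Y_1(A)$ is a nonempty simplex. For $m\ge2$, the complex $Y_m(A)$ consists of:

- fibers $F_i\cong Y_{m-1}(\overline{\{i\}})$, for $i\in A$;
- cylinders over $Y_{m-1}(\overline{\{i,j\}})$ joining $F_i$ to $F_j$, with their three-cells omitted;
- if $|A|=3$, a triangle for each vertex of $Y_{m-1}(\bar A)$.

When $|A|=3$, such a triangle exists unless $m=2$ and $A=\overline{\{a\}}$. In that case $Y_2(A)$ is a hexagon.

By induction all these complexes are connected. Except for the hexagon, van Kampen's theorem shows that the fibers generate the fundamental group, and that each cylinder identifies the groups carried by its two ends. We apply this for successive $m$.

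For $m=2$, every group is trivial except that of the hexagon.

For $m=3$, the group is trivial if $a\notin A$, and is generated by the hexagon $F_a$ if $a\in A$.

For $m=4$, the fiber $F_a$, if present, is simply connected. For $i,j\ne a$, the set $\overline{\{i,j\}}$ contains $a$, so the group of the cylinder surjects onto those of $F_i$ and $F_j$. Hence $\pi_1(Y_4(A))$ is cyclic and is generated by any one fiber $F_i$ with $i\ne a$.

So at $m=4$ all the groups are cyclic, and every inclusion $Y_m(A)\subset Y_m(A')$ is surjective on $\pi_1$. If this holds at $m$, then at $m+1$ any one fiber generates the group. So it holds at $m+1$ too. ∎

### 5.3 Tubes

Give $v\in\mathbb Z^2$ the *position* $i=v_1-v_2$ and the *time* $t=v_1+v_2$. A *staircase* is a path of east and south steps. It has one vertex at each position in an interval.

A *tube* is the set of vertices between two staircases over the same interval of positions. Its boundary consists of the staircases and its two *sides*, which are the vertices at the extreme positions. Its *duration* is the earliest time on the later staircase minus the latest time on the earlier one. A unit square is *active* if its southwest and northeast corners have different colors.

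Label the positions of a tube $0,\dots,m+1$. Take a walk $w_0,\dots,w_\ell$ in $X$. Assign to its steps times $t_1\le\dots\le t_\ell$, so that a step at site $i$ sits at the center $(i,t_j)$ of a unit square of the tube. Define
$$\sigma(i,t)=w_{\#\{j:\ t_j<t\}}(i).\tag{5.1}$$
This coloring is proper. Indeed, by parity no step at time $t$ changes site $i$, so $\sigma(i,t)$ and $\sigma(i\pm1,t+1)$ occur together in one coloring of the path.

Conversely, every coloring of the tube that is constant on each side has this form: list its active squares in order of time. The *charge of the walk* is $\sum_p\chi(p)$ over the tube.

**Lemma 5.3.** *Let $m\ge4$.*

(a) *At every vertex of $X$, every multiple of $6$ is the charge of some closed walk.*

(b) *For each $\ell$ there is $T=T(m,\ell)$ with the following property. Suppose two colorings of a tube of duration at least $T$ agree on its boundary and are constant on each side. If they have the same charge and at most $\ell$ active squares each, then they are connected by moves in its interior.*

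*Proof.* Shifting one time $t_j$ by $2$, while keeping the order, changes (5.1) at one vertex. Any two timings of a walk can be lowered in this way to their coordinatewise minimum. So all timings of a walk are connected by moves.

Elementary homotopies can also be realized by moves, given enough room. Two consecutive steps at the same site can be put at the same time, which merges or cancels them. Two commuting steps at positions of equal parity can also be put at the same time, and their order is then immaterial. For opposite parities, put them at times $t,t+1$ and shift the first to $t+2$. This changes one vertex.

By Lemma 5.1, charge therefore defines a homomorphism $\pi_1(X)\to\mathbb Z$. Give sites $0$ and $3$ the same color, and run sites $1,2$ around the hexagon of their six colorings. The six steps cover the six faces of the cube once each, so this loop has charge $\pm6$. Since $X$ is connected, (a) follows.

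Since $\pi_1(X)$ is cyclic and the homomorphism is nonzero, it is injective. The two walks in (b) are thus homotopic. There are finitely many such pairs of walks, so one value of $T$ leaves room for a homotopy of each pair. ∎

The *background* is the coloring with color $0$ on even sites and color $1$ on odd sites. A change is *small* if it is confined to a $9\times9$ square. Its charge is then at most $200$ in absolute value.

By Lemma 5.3(a), we can fix $k\ge11$ so that every multiple of $6$ in $[-200,200]$ is the charge of some change of the background in the interior of any $k\times k$ square. A *patch* is a $k\times k$ square carrying the background. Thus a patch can absorb the charge of any small change.

### 5.4 The lower bound in Theorem B

Let $g(p)$ be the distance from the unit square $p$ to the outer layer of $\Lambda$, divided by $s$. Put $f=\sum_pg(p)\chi(p)$. A move in the outer layer does not change $f$. By Lemma 5.1, any other move changes it by $O(1/s)$. So the Dirichlet form of $f$ is $O(s^{-2})$.

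For large $s$, choose $cn$ disjoint $k\times k$ squares on which $g\ge1/10$, and condition on everything outside their interiors. The interiors are then independent. By Lemma 1.1, each square has the background on its boundary with probability at least $c$. In that case two of its fillings give values of $f$ that differ by at least $6/10-O(1/s)$. Hence $\operatorname{Var}f\ge cn$ and $t_{\rm rel}\ge cns^2$.

For bounded $s$, use the indicator of one color at one vertex. ∎

## 6. Realizing changes of zero charge

In this section colorings are defined on all of $\mathbb Z^2$. An *exchange in $U$* is a change of total charge zero that is confined to the interiors of two disjoint rectangles in $U$, each with sides at most $k$. The two rectangles may be far apart.

### 6.1 Shielded rectangles

Fix a diagonal vector $d=(\pm1,\pm1)$. A vertex $v$ is *$d$-idle* if $\sigma(v)=\sigma(v+d)$. A *backward path* uses the steps $(-d_1,0)$ and $(0,-d_2)$. A rectangle $U$ is *$R$-shielded* in a finite set $\Omega\supset U$ if, for some $d$, every backward path from $U$ to $\Omega^c$ contains at least $R$ vertices outside $U$ that are $d$-idle.

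**Lemma 6.1.** *There is an absolute constant $R\ge2$ such that, if $U$ has sides at least $2k+10$ and is $R$-shielded in $\Omega$, then every exchange in $U$ can be realized by moves in $\Omega$.*

*Proof.* By symmetry take $d=(1,1)$, and put the southwest corner of $U$ at the origin. Let the exchange be $\sigma\to\sigma'$. Let $N$ be a large constant depending only on $k$, and put $R=4N+1$. We open a band on which the coloring is constant in direction $d$, and then sweep this band across $U$.

*Opening the band.* Let $\gamma_0$ be the staircase formed by the west and south sides of $U$, and put
$$A=\{v-jd:\ v\in\gamma_0,\ 1\le j\le N\}.$$
Define the *slack* as the least number of idle vertices on a backward path from $A$ to $\Omega^c$. Initially it is at least $R-2N$.

Let $D$ be the set of vertices reached by backward paths that start in $A$ and contain no idle vertex. If the slack is positive, then $D\subset\Omega$. In order of increasing time, give each $v\in D$ the old color of $v+d$.

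Each of these recolorings is a legal move. The north and east neighbors of $v$ are still unchanged and are adjacent to $v+d$. A west or south neighbor $w$ is idle or belongs to $D$. So it now has the old color of $w+d$, which is also adjacent to $v+d$. After this pass, every $v\in A$ has the old color of $v+d$.

The pass lowers the slack by at most two. To see this, note that idleness changes only on $D\cup(D-d)$. Each vertex of that set is reached from $A$ by a backward path with at most two formerly idle vertices. In any path from $A$ to $\Omega^c$, replace the part up to its last visit to that set by such a path.

We can therefore make $N$ passes. Afterwards $v-jd$ has color $\sigma(v)$ for all $v\in\gamma_0$ and $0\le j\le N$. Every vertex of $D$ has a negative coordinate, so the passes neither read nor change the interior of $U$. The same passes thus apply to $\sigma'$.

*Sweeping the band.* Choose staircases $\gamma_0,\dots,\gamma_p$ between the northwest and southeast corners of $U$, ending with the north and east sides. Each step should pass either one of the two rectangles of the exchange, or one unit square outside them. This is possible because a horizontal or vertical line separates the rectangles. Sweep the two parts of $U$ in turn. In each part, first pass the squares that must precede its rectangle, then the rectangle, and then the rest. Note that $\sigma=\sigma'$ on each $\gamma_j$.

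Define a coloring $C_j$ of $U\cup A$ as follows:

- for $v\in U$ weakly earlier than $\gamma_j$, put $\sigma'(v)$ at $v-Nd$;
- for $v\in\gamma_j$, put $\sigma(v)$ at $v,v-d,\dots,v-Nd$ (these vertices form the band);
- for $v\in U$ weakly later than $\gamma_j$, put $\sigma(v)$ at $v$.

These colorings are proper and agree on the boundary of $U\cup A$. Let $q_j$ be the charge of the part of the exchange that $\gamma_j$ has passed. It is a bounded multiple of $6$, and $q_0=q_p=0$.

For an interval $I$ of $2k+10$ positions, form $C_{j,I}$ by inserting into the band over $I$ a closed walk of charge $-q_j$, using (5.1). By Lemma 5.3(a), these walks can be chosen with bounded length. Use the trivial walk when $q_j=0$.

For large $N$, Lemma 5.3(b) gives two kinds of connection by moves. First, $C_{j,I}$ is connected to $C_{j,I+1}$, using the band over $I\cup(I+1)$ as the tube. Second, $C_{j,I}$ is connected to $C_{j+1,I}$ whenever $I$ covers the region between $\gamma_j$ and $\gamma_{j+1}$. Here the tube lies over $I$, between $\gamma_j-Nd$ and $\gamma_{j+1}$. In both cases the charges agree, and the width and the number of active squares are bounded in terms of $k$.

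Thus $\sigma$ is connected to the coloring that equals $C_p$ on $U\cup A$ and equals the result of the passes elsewhere. The same argument for the trivial exchange $\sigma'\to\sigma'$ connects $\sigma'$ to this coloring. ∎

### 6.2 Growing a shield

Partition $\mathbb Z^2$ into $2\times2$ *tiles*. A tile is *clean* if it carries the background. Any tile can be cleaned by a small change that preserves all clean tiles: set it to the background, and recolor the adjacent tiles that are not clean by Lemma 1.1.

In coordinates centered at a vertex $o$, put
$$X_r=\{v:\ |v|\le r,\ \min(|v_1+v_2|,|v_1-v_2|)\le R\},$$
$$Z_r=\{v:\ 0.9r\le|v|\le1.1r,\ \min(|v_1|,|v_2|)\le0.2r\}.$$
So $X_r$ is a thick diagonal cross, and $Z_r$ lies near the midpoints of the sides of $B_r(o)$. Let $A_r(o)$ be the event that both of the following hold.

1. Each of the four squares $(\pm[0.6r,0.7r])\times(\pm[0.6r,0.7r])$ contains at least $r^{3/2}$ disjoint patches at distance more than $R+10$ from the diagonals.
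2. For each $d$, every horizontal or vertical segment of $\lceil\sqrt r\,\rceil$ vertices in $Z_r$ contains at least $R$ vertices that are $d$-idle.

Let $r_0$ be a large absolute constant. Call $o$ a *seed of range $L$* if all tiles meeting $X_{r_0}$ are clean and $A_r(o)$ holds for $r_0\le r\le L$.

**Lemma 6.2.** *Let $o$ be a seed of range $L\ge10r_0$. Then every exchange in*
$$V=o+[0.8L,0.85L]\times[0.9L,0.95L]$$
*can be realized by moves in $B_{2L}(o)$.*

*Proof.* We clean the tiles meeting $X_r$ for $r=r_0,\dots,L$ in turn. Passing from $r$ to $r+1$ requires cleaning $O(R)$ tiles near the corners of $B_r(o)$. For each tile, place the opposite charge in an intact patch from condition 1 in the same quadrant.

Such a patch exists. Only $O(Rr)$ patches have been used so far, and each overlaps at most four of the $r^{3/2}$ candidates. Note also that all changes made so far lie in $B_{0.7r}(o)$ or near the diagonals. So condition 2 still holds at scale $r$.

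We must realize each of these exchanges by moves. By symmetry consider the northeast corner, with $d=(1,1)$ and $U=[\lfloor r/2\rfloor,r+10]^2$. A backward path from $U$ that leaves $B_{2r}(o)$ crosses the line $v_1+v_2=0$ at some point $(-a,a)$. There are three cases.

- If $|a|\le r-2R$, the $R$ vertices of the path starting there lie in $X_r$, and so do their translates by $d$. These vertices are idle.
- If $a>r-2R$, the path stays within $2R+10$ rows while $0\le v_1\le0.1r$. It therefore contains a horizontal segment of $\lceil\sqrt r\,\rceil$ vertices in $Z_r$, and condition 2 supplies $R$ idle vertices.
- The case $a<-(r-2R)$ is symmetric.

So $U$ is $R$-shielded, and Lemma 6.1 applies.

Now let $\sigma\to\sigma'$ be an exchange in $V$. The seed conditions and the net changes just described do not involve $V$. We can therefore make the same net changes to $\sigma$ and to $\sigma'$, although the moves realizing them may differ. The two resulting colorings differ by the given exchange, and $X_L$ is clean in both. By the first case above, $V$ is $R$-shielded in $B_{2L}(o)$. Apply Lemma 6.1 once more. ∎

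## 7. The upper bound in Theorem B

### 7.1 A product space

We start from (4.1). Fix the walls and their colors in $\Lambda$. To treat the free boundary, we extend the coloring to $\mathbb Z^2$. Moves in the extension restrict to moves, or to no change, in $\Lambda$.

Extend the wall colors greedily to the rest of the walls, coloring the crossing points first. Then color each cell in two stages. First color its part in $\Lambda$ by the true conditional law. Then color its part outside $\Lambda$ uniformly given the adjacent colors, which Lemma 1.1 permits. The cells are independent. We index them by $z\in\mathbb Z^2$ in the natural way.

Let $G_z$ be the event that the cell $z-(820,920)$ contains a seed of range $L=1000M$. It has two properties.

- On $G_z$, every exchange in the $5\times5$ array of cells centered at $z$, with the walls between them, can be realized by moves within distance $3000M$ of cell $z$. This is Lemma 6.2.
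- The event depends only on cells $z'$ with $|z'-z|\le3000$ and $z'_1+z'_2\le z_1+z_2-300$. This holds because, relative to $o$, the seed conditions involve only vertices with $v_1+v_2\le1.4L$.

Call $z$ *good* if $G_z$ holds and cell $z$ contains a patch.

**Lemma 7.1.** *As $M\to\infty$, a cell is good with probability tending to one, uniformly in the cell, in $\Lambda$, and in the walls and their colors.*

*Proof.* By a *line* we mean a wall or a line through a side of $\Lambda$. We can force two kinds of local event.

A $k\times k$ square at distance at least $10$ from all lines can be made a patch by recoloring it and a collar of width two, using Lemma 1.1.

A vertex $v$ at distance more than $10$ from all crossings of lines can be made $d$-idle. We work at the first stage if $v,v+d\in\Lambda$, and at the second otherwise. Let $w$ be whichever of $v,v+d$ is farther from the vertices fixed before that stage, and give $w$ the color of the other. This creates no conflict with a fixed vertex, since any fixed neighbor of $w$ is adjacent to both. The vertices of this stage that lie on the side of $w$, within distance four of the pair, form a rectangle. After the pair is removed, every component of this rectangle contains a $2\times2$ square. Lemma 1.1 completes the recoloring.

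Each of these events therefore has probability at least $c$, given the earlier stage and the colors of its own stage outside a bounded neighborhood. For well-separated events, expose those of the first stage first. Their indicators then dominate independent Bernoulli variables of parameter $c$. Binomial tail bounds give
$$\mathbb P(A_r(o)\text{ fails})\le Cr^2e^{-c\sqrt r}.\tag{7.1}$$
They also show that a cell contains a patch with probability tending to one.

Every cell contains a rectangle with sides at least $M/4$ that meets no line. Place in it $cM$ well-separated squares of side $3\sqrt M$. Let $o$ be the center of one of them, and condition on the colors in the others. The tiles meeting $X_{r_0}$ are clean with probability at least some $\delta(r_0)>0$. For $r_0\le r\le\sqrt M$, the bound (7.1) remains valid after we condition on this too, because the recolorings that prove it avoid those tiles and the other squares.

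Choose $r_0$ so that the sum of (7.1) over $r\ge r_0$ is at most $1/2$. Each center is then a seed of range $\sqrt M$ with conditional probability at least $\delta(r_0)/2$. So some center is such a seed with probability tending to one. Finally, by (7.1) and a union bound, with probability tending to one $A_r(o)$ holds for all $o$ in the cell and all $\sqrt M\le r\le L$. ∎

### 7.2 Corridors of good cells

Let $J$ be the least integer with $2^J\ge s+2$. For $0\le j\le J$, define a rectangle of cells by
$$\Gamma_j(z)=\begin{cases}z-[1,2^{j+1}]\times[1,2^j],&j\text{ even},\\ z-[1,2^j]\times[1,2^{j+1}],&j\text{ odd}.\end{cases}$$
Let $E_{z,j}$ be the event that $\Gamma_j(z)$ has at least $2^{j-1}$ disjoint crossings by good cells in its long direction. It depends only on cells that have smaller coordinate sum than $z$ and lie within distance $b_j=2^{j+1}+3000$ of $z$.

Suppose $E_{z,j}$ fails. By Menger's theorem and planar duality, $\Gamma_j(z)$ contains a self-avoiding path of $2^j$ cells, with diagonal steps allowed, at least half of which are not good. Goodness has a bounded range of dependence. Counting paths and using Lemma 7.1, we get
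$$\mathbb P(E_{z,j}^c)\le\epsilon^{2^j},\qquad\text{where }\epsilon\to0\text{ as }M\to\infty .$$
Fix $M$ so large that (4.1) holds and
$$\sum_{j\ge0}(2b_j+1)\,\epsilon^{2^{j-1}}\le\tfrac12.\tag{7.2}$$
Let $I_z$ be the indicator of $\bigcap_{j\le J}E_{z,j}$, and let $\operatorname{Var}_z$ denote the variance in the coloring of cell $z$. The next lemma is a case of the constrained Poincaré inequality of Martinelli and Toninelli [15]. We include its proof.

**Lemma 7.2.** *In the product space, every function $f$ of the coloring of $\Lambda$ satisfies $\operatorname{Var}f\le4\sum_z\mathbb E[I_z\operatorname{Var}_zf]$.*

*Proof.* Only finitely many cells matter. Order them by coordinate sum, breaking ties arbitrarily. Let $f=\sum_Sf_S$ be the orthogonal (Efron–Stein) decomposition over sets of cells. Put $g_z=\sum_{S\ni z}f_S$, and let $P_z$ average over the cells before $z$. Then $\operatorname{Var}f=\sum_z\|P_zg_z\|_2^2$.

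Write $1=I_z+\sum_j\mathbf 1_{F_{z,j}}$, where $F_{z,j}$ is the event that $j$ is the first index for which $E_{z,j}$ fails. Let $P_{z,j}$ average over the cells before $z$ at distance more than $b_j$ from $z$. By Cauchy–Schwarz,
$$\|P_z(\mathbf 1_{F_{z,j}}g_z)\|_2^2=\|P_z(\mathbf 1_{F_{z,j}}P_{z,j}g_z)\|_2^2\le\epsilon^{2^j}\|P_{z,j}g_z\|_2^2 .$$
A term $f_S$ occurs in $P_{z,j}g_z$ only if $z$ is within distance $b_j$ of the first cell of $S$. Hence $\sum_z\|P_{z,j}g_z\|_2^2\le(2b_j+1)^2\operatorname{Var}f$. The triangle inequality and (7.2) now give
$$\sqrt{\operatorname{Var}f}\le\Bigl(\sum_z\|I_zg_z\|_2^2\Bigr)^{1/2}+\tfrac12\sqrt{\operatorname{Var}f}.$$
Since $I_z$ does not depend on cell $z$, we have $\|I_zg_z\|_2^2=\mathbb E[I_z\operatorname{Var}_zf]$. ∎

### 7.3 Carrying the charge out of the box

Suppose that cell $z$ meets $\Lambda$, that $I_z=1$ for $\sigma$, and that $\sigma'$ differs from $\sigma$ only in cell $z$.

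For each $j\le J$, choose one of the disjoint crossings of $\Gamma_j(z)$ uniformly at random. Consecutive crossings intersect, and the first contains $z-(1,1)$. One of the last two reaches a cell disjoint from $\Lambda$. So their union contains a path $\pi$ of good cells from $z-(1,1)$ to such a cell. Every cell $u\in\pi$ satisfies $0<|u-z|\le8s$, and
$$\mathbb P(u\in\pi)\le\sum_{j:\ 2^{j+1}\ge|u-z|}2^{1-j}\le\frac{8}{|u-z|}.\tag{7.3}$$

We can pass from $\sigma$ to $\sigma'$ by at most $M^2$ small changes in cell $z$. To do so, cut the cell into a grid of rectangles with sides two or three. Give them their target colors one at a time, each time recoloring the adjacent untreated rectangles by Lemma 1.1.

Perform each small change as an exchange, placing the opposite charge in a patch of the first cell of $\pi$. Then carry that charge along $\pi$ by further exchanges, each of which restores one patch and alters the next. In the last cell, restore the patch directly. This has no effect on $\Lambda$.

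When we use $G_u$ for $u\in\pi$, the current coloring differs from $\sigma$ only in cells $z$ and $u$. The event $G_u$ depends on neither, so it still holds. The exchange is therefore realized by moves within distance $3000M$ of cell $u$. After loops are erased, the number of these moves is bounded.

Let $N_u$ be the set of vertices of $\Lambda$ within distance $3000M$ of cell $u$. Let $\Phi_{z,u}(\sigma)$ be the maximum of $|f(\tau)-f(\tau')|$ over moves $\tau\to\tau'$ at vertices of $N_u$, where $\tau$ is a coloring of $\Lambda$ that agrees with $\sigma$ outside $N_u$ and cell $z$. An empty maximum is zero. Averaging over $\pi$, and using (7.3) and Cauchy–Schwarz, we obtain
$$|f(\sigma)-f(\sigma')|^2\le\Bigl(C\sum_{0<|u-z|\le8s}\frac{\Phi_{z,u}(\sigma)}{|u-z|}\Bigr)^2\le Cs\sum_{0<|u-z|\le8s}\frac{\Phi_{z,u}(\sigma)^2}{|u-z|}.\tag{7.4}$$

For $v\in\Lambda$ put
$$D_v=\sum_{\tau\to\tau'\text{ a move at }v}\mu_\Lambda(\tau)\,\bigl(f(\tau)-f(\tau')\bigr)^2 .$$
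The Dirichlet form of Glauber dynamics is $\mathcal E(f)=\frac1{8n}\sum_vD_v$. The measure $\mu_\Lambda$ is uniform, and for fixed $z,u$ each $\tau$ arises from boundedly many colorings $\sigma$ of $\Lambda$. Hence $\mu_\Lambda(\Phi_{z,u}^2)\le C\sum_{v\in N_u}D_v$.

Combine (4.1), Lemma 7.2 and (7.4). For each $u$, the sum of $1/|u-z|$ over $0<|u-z|\le8s$ is at most $Cs$. Each vertex lies in boundedly many sets $N_u$. Therefore
$$\operatorname{Var}_{\mu_\Lambda}f\le Cs^2\sum_vD_v\le Cns^2\,\mathcal E(f).$$
This proves $t_{\rm rel}\le Cns^2$. The Glauber kernel is positive semidefinite, and every coloring has stationary mass at least $4^{-n}$. The standard spectral estimate [12] gives the bound on the mixing time. ∎
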